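\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\HH}{\mathcal{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Sym}{\mathfrak{S}}
\newcommand{\SL}{\mathit{SL}}
\newcommand{\PSL}{\mathit{PSL}}
\newcommand{\PGL}{\mathit{PGL}}
\DeclareMathOperator{\fpr}{fpr}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\tr}{tr}
\renewcommand\ge\geqslant
\renewcommand\le\leqslant

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}{Corollary}[theorem]
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem*{remark*}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{On Modular Equations Parametrized by Radicals}
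\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The elliptic modular equation of degree $N>1$ has a rational parametrization
for only fourteen values of $N$, but it has a parametrization by radicals for
infinitely many. It is shown that the latter values involve only finitely many
primes, even if the parameter may be any modular function of any level. More
precisely, if $j(\tau)$ and $j(N\tau)$ can be obtained from a modular function
by extracting radicals and solving equations of degree at most $n$, then every
prime factor of $N$ is at most $n^C$, with $C$ an absolute constant. So up to
the exponent, Galois's theorem on the modular equation survives every modular
change of the independent variable. The proof rests on a restriction on the
monodromy groups of all non-modular maps from congruence modular curves.
\end{abstract}

\maketitle

\section{Introduction}

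\subsection{Context and overview}

The classical modular equation of degree $N$ relates $j(\tau)$ to $j(N\tau)$,
and is a plane model of the curve $X_0(N)$. It is unwieldy, and the
traditional remedy is to express both variables through an auxiliary
parameter. Maier~\cite{Maier}, following Klein, Gierster and Fricke, tabulated
the rational parametrizations of the fourteen equations of genus zero, and
carried them over to Ramanujan's theories of signature $2,3,4$. No other
degree $N>1$ admits a rational parametrization.

With radicals one can go further. A square root suffices if $X_0(N)$ is
hyperelliptic, as it is for $N=71$. Radicals suffice for any curve of genus at
most $6$; the case of $X_0(58)$ is worked out by Harrison~\cite{Harrison}.
This is in contrast with Galois's theorem that for a prime $p\ge5$, one cannot
pass from $j(\tau)$ to $j(p\tau)$ by radicals and equations of degree less
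than $p$. A good choice of parameter can remove Galois's obstruction, and one
may ask whether it always can. We show that it cannot.

By a \emph{modular function} we mean a nonconstant meromorphic function on
some principal congruence curve $X(L)$. Neither its level nor its Fourier
coefficients are restricted.

\begin{definition}
Let $n\ge4$. A function is \emph{$n$-radical in $t$} if it lies in a field
obtained from $\CC(t)$ by finitely many adjunctions, each of a radical or of a
root of a polynomial of degree at most $n$. Thus `$4$-radical' means
`expressible by radicals'.
\end{definition}

Our main result, Theorem~\ref{thm:main}, is that there is an absolute constant
$C$ with the following property. \emph{If $j(\tau)$ and $j(N\tau)$ are both
$n$-radical in some modular function, then}
\begin{equation}\label{eq:main}
\prod_{p\mid N,\ p>n}p\ \le\ n^C .
\end{equation}
In particular, no modular equation whose degree has a large prime factor can
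be parametrized by radicals in a modular function. For prime degree $p$, an
auxiliary equation of degree at least $p^{1/C}$ is needed once $p$ is large.
Only the exponent can be improved, since degree $p+1$ always suffices.

The inequality (\ref{eq:main}) comes from a statement about the parameter
itself, Theorem~\ref{thm:parameter}. \emph{If $j$ is $n$-radical in a modular
function $t$, then the invariance group of $t$ has covolume at most $n^C$.}
So, up to conjugation, the modular functions from which $j$ can be recovered
by radicals live on finitely many modular curves.

Whether every curve can be parametrized by radicals was asked by Enriques in
1897. Zariski~\cite{Zariski} proved that a general curve of genus at least $7$
has no map to $\mathbb{P}^1$ with solvable monodromy. He also asked whether
the same holds for every cover of a general curve of large genus; see Pirola
and Schlesinger~\cite{PS}. His proof counts moduli, and says nothing about a
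given curve. The work of Guralnick--Thompson~\cite{GT},
Neubauer~\cite{Neubauer} and Neftin--Zieve~\cite{NZ} applies to all curves,
but it restricts the maps whose degree is large compared with the genus.
Abramovich's gonality bound~\cite{Abramovich} shows that a function on
$X_0(N)$ has large degree, but it does not exclude a long tower of small
steps, such as exists on $X_0(2^a)$. We know of no earlier proof that any
curve $X_0(N)$ lacks a solvable map to $\mathbb{P}^1$.

Our result gives Zariski's conclusion for $X_0(N)$ and for all its congruence
covers, whenever $N$ has a large prime factor. It does not treat arbitrary
covers, so Zariski's further question is not settled here. We have not
computed $C$.

\subsection{Detailed overview}

The central statement is Theorem~\ref{thm:key}. It concerns an indecomposable
map $f:X\to Y$, where $X$ is a congruence curve of large hyperbolic area $v$
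and $f$ is not a projection between modular curves. The monodromy group $G$ of
$f$ is primitive. Its \emph{subdegrees} are the sizes of the orbits of a point
stabilizer on the remaining points. They are the degrees of the nondiagonal
components of $X\times_YX$, viewed as correspondences on $X$.

In \S\ref{sec:corr} we show that every correspondence on $X$ of degree at most
$v/(\log v)^5$ is modular. Hence all subdegrees of $G$ are large. The use of
the Eichler--Shimura relation together with gonality is borrowed from the work
on automorphisms by Kenku--Momose~\cite{KM} and
Dose--Lido--Mercuri~\cite{DLM,DLM2}. The arguments of \cite{KM,DLM} first
control fields of definition, which is complicated by complex multiplication.
We use instead an identity, Eq.~(\ref{eq:identity}), that holds for every
endomorphism of the Jacobian.

In \S\ref{sec:groups} we show that if the composition factors of $G$ are
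small, then large subdegrees force $G$ to have derived length at most $3$.
This leaves groups such as that of the maps $x\mapsto ax+b$ of a finite field.
They are excluded geometrically in \S\ref{sec:short}: they would produce short
loops on too much of $X$. The estimates needed for this are derived in
\S\ref{sec:prelims}, and the theorems are proved in \S\ref{sec:final}. Three
facts from group theory are collected in the Appendix. Only the last uses the
classification of finite simple groups, and it is not needed when $n=4$.

Throughout, $c,C$ denote positive absolute constants, which may change from
line to line. Implied constants are absolute, and `$v$ is large' means that
$v$ exceeds an absolute constant.

\section{Preliminaries: Congruence Groups}
\label{sec:prelims}

A \emph{congruence group} is a discrete subgroup $\Gamma<\PSL(2,\RR)$ that
contains some $\Gamma(L)$. We write $X=X_\Gamma$ for the compactification of
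$\Gamma\backslash\HH$, $g$ for its genus, $v=v(\Gamma)$ for the hyperbolic
area of $\Gamma\backslash\HH$, and $\varpi:\HH\to X$ for the projection.

By Helling~\cite{Helling}, $\Gamma$ is conjugate under $\PGL^+(2,\QQ)$ to a
subgroup of $\Gamma_0(D)^+$, the extension of $\Gamma_0(D)$ by its
Atkin--Lehner involutions, for some squarefree $D$. Conjugation changes
neither $X$ nor $v$, and through \S\ref{sec:short} we assume
$\Gamma\le\Gamma_0(D)^+$. Let $\Gamma'$ denote $\Gamma\cap\Gamma_0(D)$, and
also its preimage in $\SL(2,\ZZ)$. It contains the square of every element of
$\Gamma$. One has $v\ge\frac\pi3\prod_{p\mid D}\frac{p+1}2\ge\sqrt D$ and
$[\Gamma:\Gamma']\le D$, so $[\Gamma(1):\Gamma']\le v^3$.

We shall use the standard fact \cite[Ch.~IV, \S3.4]{Serre} that if a prime
$p\ge7$ divides the level of $\Gamma'$, then the image of $\Gamma'$ in
$\SL(2,\FF_p)$ is a proper subgroup.

\begin{lemma}\label{lem:basic}
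The gonality of $X$ is at least $v/120$. Also, $\Gamma\ge\Gamma(L)$ for some
multiple $L\ge3$ of $D$ such that $\prod_{p\mid L}p\le30v^5$.
\end{lemma}

\begin{proof}
By \cite{Abramovich}, the gonality of $X_{\Gamma'}$ is at least
$\frac7{800}[\Gamma(1):\Gamma']\ge v(\Gamma')/120$. The map $X_{\Gamma'}\to X$
has degree $v(\Gamma')/v$, and the first claim follows. The group
$\SL(2,\FF_p)$ is generated by elements of order $p$, so its proper subgroups
have index at least $p$. Hence the product of the primes $p\ge7$ dividing the
level of $\Gamma'$ is at most $[\Gamma(1):\Gamma']\le v^3$. Let $L$ be $3D$
times this level.
\end{proof}

The next two results say that $\Gamma\backslash\HH$ has few short loops.
Estimates of this kind are familiar from the theory of Benjamini--Schramm
convergence \cite{seven,Raimbault}. We prove the uniform version that we need.

\begin{lemma}\label{lem:margulis}
There is an absolute constant $\eta\in(0,\frac13]$ such that if $v$ is large,
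then for each $\tau\in\HH$, the elements of\/ $\Gamma$ that move $\tau$ by at
most $R:=5\eta\log v$ generate an elementary group.
\end{lemma}

\begin{proof}
By Dickson's list, a proper subgroup of $\SL(2,\FF_p)$ is metabelian or has
order dividing $240$. Let $e=|\SL(2,\ZZ/60)|$. The nontrivial word
$w(a,b)=[[a^e,b^e],[a^e,b^{-e}]]$ is then a law in all these subgroups, and in
$\SL(2,\ZZ/60)$. Being a commutator, $x=w(a,b)$ is well defined in $\SL_2$ for
$a,b\in\PGL_2$. Put
\[
x_1=x,\quad x_2=yxy^{-1},\quad x_3=zxz^{-1},\qquad
\Phi(a,b,y,z)=\tr\prod_{i=1}^3(x_i-x_i^{-1}).
\]
Up to sign, $\Phi$ is the determinant of the three traceless matrices
$x_i-x_i^{-1}$ in a basis of $\mathfrak{sl}_2(\ZZ)$. It is a nonzero regular
function on $\PGL_2^4$, and so is $\Phi(a^2,b^2,y^2,z^2)$.

Suppose the elements moving $\tau$ by at most $R$ generate a non-elementary
group. By Lemma~\ref{lem:escape}, there are $a,b,y,z\in\Gamma'$ that move
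$\tau$ by $O(R)$, such that the integer $\delta=\Phi(a,b,y,z)$ is nonzero. As
$\Phi$ is invariant under conjugation, $|\delta|\le Ce^{CR}$.

Let $p$ divide the level of $\Gamma'$. Then $x_i\equiv1\pmod p$, and
$x_i\equiv 1\pmod4$ if $p=2$. So the $p$-adic logarithms $Y_i=\log x_i$ are
defined, and $x_i-x_i^{-1}$ is a unit times $2Y_i$. The $\ZZ_p$-span of the
$Y_i$ therefore contains $p^k\mathfrak{sl}_2(\ZZ_p)$, where
$k=\operatorname{ord}_p\delta\ge1$. Given $m\ge2k$ and
$W\in\mathfrak{sl}_2(\ZZ_p)$, write $p^mW=\sum c_iY_i$ with
$c_i\in p^{m-k}\ZZ_p$. Then
\[
x_1^{c_1}x_2^{c_2}x_3^{c_3}\equiv1+p^mW\pmod{p^{m+1}}.
\]
By successive approximation, the closure of $\langle x_1,x_2,x_3\rangle$ in
$\SL(2,\ZZ_p)$ contains every matrix congruent to $1$ modulo $p^{2k}$. This
closure is a pro-$p$ group. So the closure in the product of the
$\SL(2,\ZZ_p)$, over the primes dividing the level, is the product of the
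separate closures. The level of $\Gamma'$ therefore divides $\delta^2$, and
$v\le C\delta^6\le Ce^{CR}$. This is impossible if $\eta$ is small and $v$ is
large.
\end{proof}

\begin{proposition}\label{prop:thin}
Let $v$ be large and $1\le r\le R/2$. Let
$\Theta_r\subset\Gamma\backslash\HH$ be the image of the set of points moved
by at most $r$ by a nontrivial element of\/ $\Gamma$. Then $\Theta_r$ has area
$O(e^rv^{1-\eta})$. The number of cusps and elliptic points is
$O(v^{1-\eta})$, and so
\begin{equation}\label{eq:genus}
0\le v-4\pi(g-1)=O(v^{1-\eta}).
\end{equation}
\end{proposition}

\begin{proof}
The points moved by at most $r$ by a primitive parabolic element form a
horoball, whose quotient by that element has area $2\sinh(r/2)$. When $r=R$,
the horoballs based at distinct points are disjoint, by
Lemma~\ref{lem:margulis}. So there are $O(ve^{-R/2})$ cusps, and parabolic
elements contribute $O(ve^{(r-R)/2})$ to the area of $\Theta_r$.

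Since squares of elements of $\Gamma$ lie in $\Gamma(1)$, elliptic elements
have order at most $6$, and the translation lengths of hyperbolic elements are
bounded below. Let $B\subset\HH$ be a disc of radius $R/4$. The elements that
move some point of $B$ by at most $r$ lie in one elementary group, which is
cyclic or infinite dihedral. The points moved by at most $r$ by its elliptic
or hyperbolic elements lie within $r/2+O(1)$ of one geodesic. They fill a
fraction $O(Re^{r/2-R/4})$ of $B$. Averaging over the center of $B$ gives the
bound for $\Theta_r$.

Two elliptic points of $\HH$ at distance at most $1$ have stabilizers that
generate an infinite dihedral group. It contains a translation by twice their
distance, so this distance is bounded below. The elliptic points of
$\Gamma\backslash\HH$ thus have disjoint neighborhoods of area at least $c$ in
$\Theta_1$, which bounds their number. Now (\ref{eq:genus}) follows from the
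Gauss--Bonnet formula.
\end{proof}

\section{Correspondences of Low Degree}
\label{sec:corr}

A \emph{correspondence} on $X$ is a divisor on $X\times X$ with no horizontal
or vertical components. It sends a point $x$ to a divisor $Z(x)$, and induces
an endomorphism of the Jacobian. Products denote composition.

\begin{lemma}\label{lem:gonality}
Let $Z_1,Z_2$ be effective correspondences with $\deg Z_i(x)<v/240$. If they
induce the same endomorphism of the Jacobian, they are equal.
\end{lemma}

\begin{proof}
The divisors $Z_1(x)+Z_2(y)$ and $Z_2(x)+Z_1(y)$ are linearly equivalent, and
their degree is less than the gonality. So they are equal, and $Z_1(x)-Z_2(x)$
does not depend on $x$. There being no horizontal components, it is zero.
\end{proof}

\begin{theorem}\label{thm:corr}
Let $v$ be large, and let $Z$ be an irreducible correspondence on $X$, both
projections of which have degree at most $v/(\log v)^5$. Then there is an
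$h\in\PSL(2,\RR)$ such that $(\varpi\tau,\varpi h\tau)\in Z$ for all
$\tau\in\HH$.
\end{theorem}

\begin{proof}
Take $L$ as in Lemma~\ref{lem:basic}. By Chebyshev's estimate, there is a
prime $\ell\nmid L$ with $\ell=O(\log v)$. Fix a place of $\overline\QQ$ above
$\ell$, and let $\sigma\in\operatorname{Aut}(\CC)$ extend the square of a
Frobenius element at this place.

\emph{Two operators.} A noncuspidal point of the tower of principal congruence
curves of level prime to $\ell$ is a pair $(E,\alpha)$. Here $E$ is an
elliptic curve, and $\alpha$ is a basis of its prime-to-$\ell$ Tate module
with the standard Weil pairing. Define
\[
T(E,\alpha)=\sum_K\,(E/K,\ \ell^{-1}\alpha),\qquad
\varphi(E,\alpha)=(E^\sigma,\ \ell^{-1}\alpha^\sigma),
\]
where $K$ runs over the $m=\ell^2+\ell$ cyclic subgroups of order $\ell^2$. In
both formulas, the factor $\ell^{-1}$ restores the Weil pairing. An element of
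$\Gamma$ is represented by an integer matrix of determinant prime to $\ell$.
It acts on the tower by passing along the isogeny of that degree which has
this matrix in the given bases. This commutes with $T$ and $\varphi$, as does
any change of basis. So on both $X(L)$ and $X$ we obtain a symmetric
correspondence $T$ and a $\sigma$-semilinear automorphism $\varphi$. The
correspondence $Z^\varphi:=(\varphi\times\varphi)(Z)$ has the same degrees as
$Z$.

Endomorphisms of the Jacobian of $X$ are defined over $\overline\QQ$. By
Lemma~\ref{lem:gonality}, so is $Z$. Hence the orbit of $Z$ under $\varphi$ is
finite. Let $Z_*$ be its sum.

\emph{An identity.} The Jacobian of $X(L)$ has good reduction at $\ell$, and
reduction is injective on its endomorphisms. On points, $\varphi$ reduces to
the morphism $F(E,\alpha)=(E^{(\ell^2)},\ell^{-1}\alpha^{(\ell^2)})$, of
degree $\ell^2$. The Eichler--Shimura relation \cite[Ch.~7]{Shimura}, squared,
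reads
\[
T=F+F^t+(\ell-1)
\]
on the reduced Jacobian. Put $U=T-(\ell-1)$, and let $u=F/\ell$ in the
endomorphism algebra. Since $F^tF=\ell^2$, we have $U=\ell(u+u^{-1})$. Also,
$W^\varphi=uWu^{-1}$ for each correspondence $W$ on $X(L)$ over
$\overline\QQ$. Multiplying out gives
\begin{equation}\label{eq:identity}
U\bigl(W^\varphi+W^{\varphi^{-1}}\bigr)U
=U^2W+WU^2+\ell^2\bigl(W^{\varphi^2}+W^{\varphi^{-2}}-2W\bigr).
\end{equation}
This therefore holds on the Jacobian in characteristic zero. The projection
$\nu:X(L)\to X$ and its transpose commute with $T$ and $\varphi$. Replacing
$W$ by $\nu^tW\nu$ shows that (\ref{eq:identity}) also holds on the Jacobian
of $X$, for correspondences $W$ on $X$.

Let $W$ be in the orbit of $Z$. Expand (\ref{eq:identity}) in terms of $T$,
and move terms so that both sides are effective. Their degrees are
$O(\ell^4v/(\log v)^5)$, which is less than $v/240$. By
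Lemma~\ref{lem:gonality}, (\ref{eq:identity}) is an equality of divisors.
Summing over the orbit yields
\begin{equation}\label{eq:commutator}
T^2Z_*-2\,TZ_*T+Z_*T^2=0 .
\end{equation}

\emph{Lifting to $\HH$.} Let $W$ be an effective correspondence and
$\tau\in\HH$. For $\tau'$ near $\tau$, the points of $W(\varpi\tau')$ are
given by Puiseux series. Call such a branch \emph{regular} if it equals
$\varpi h(\tau')$, with $h$ a holomorphic map from a neighborhood of $\tau$ to
$\HH$. Let $b_W(\tau)$ be the number of irregular branches, with multiplicity.
Then $b_W$ is a finitely supported function on $\Gamma\backslash\HH$, additive
in $W$.

One has $T(\varpi\tau)=\sum_{i=1}^m\varpi\gamma_i\tau$, for fixed
$\gamma_i\in\PSL(2,\QQ)$. As $T$ is symmetric, it takes regular branches to
regular ones and irregular branches to irregular ones. Hence $b_{TW}=mb_W$.
Also $b_{WT}=Tb_W$, where $(Tb)(\tau)=\sum_ib(\gamma_i\tau)$. So
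(\ref{eq:commutator}) gives
\[
(T-m)^2\,b_{Z_*}=0 .
\]
But $T-m$ is injective on finitely supported functions. Indeed, if
$Tb=mb\ne0$, the set where $|b|$ is largest is finite and stable under $T$.
This is impossible, because iterating $T$ on $\varpi\tau$ reaches
$\varpi(\ell^{2a}\tau)$ whenever $\ell^a\equiv1\pmod L$, and these points tend
to a cusp. Therefore $b_{Z_*}=0$, and so $b_Z=0$.

It follows that the germs $h$ with $(\varpi\tau,\varpi h(\tau))\in Z$ form a
covering space of $\HH$. Each thus extends to a holomorphic map
$h:\HH\to\HH$. The same argument applies to the transpose of $Z$, so a local
inverse of $h$ extends as well. Hence $h$ is an automorphism of $\HH$.
\end{proof}

\begin{corollary}\label{cor:subdegree}
Let $v$ be large, and let $f:X\to Y$ be a nonconstant map of curves such that
$f\circ\varpi$ is invariant under no element of $\PSL(2,\RR)$ outside
$\Gamma$. Then every subdegree of the monodromy group of $f$ exceeds
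$v/(\log v)^5$.
\end{corollary}

\begin{proof}
Otherwise the theorem applies to a nondiagonal component $Z$ of $X\times_YX$.
The resulting $h$ leaves $f\circ\varpi$ invariant, so it lies in $\Gamma$.
Then $Z$ is the diagonal, a contradiction.
\end{proof}

\section{Covers of Small Derived Length}
\label{sec:short}

Corollary~\ref{cor:subdegree} says little about a doubly transitive group of
degree comparable to $v$. The following proposition deals with the solvable
groups of this kind.

\begin{proposition}\label{prop:short}
If $v$ is large, there is no map $f:X\to Y$, of degree $d$ and with monodromy
group $G$, such that
\begin{enumerate}
\item $v/(\log v)^5\le d\le v\log v$;
\item $G$ has derived length at most $3$, and $|G|\le d^3$;
\item each nontrivial element of $G$ fixes at most $\sqrt d$ points.
\end{enumerate}
\end{proposition}

\begin{proof}
Suppose $f$ exists. By (\ref{eq:genus}), $2\le g\le v$. Each branch point
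contributes at least $d/4$ to the Hurwitz formula. So the genus of $Y$ and the
number of branch points are $O((\log v)^5)$. Uniformize the Galois closure of
$f$ as $\Lambda_0\backslash\HH$, with $\Lambda_0$ cocompact and torsion-free.
Then $X=\Lambda_1\backslash\HH$ and $Y=\Lambda\backslash\HH$ for Fuchsian
groups $\Lambda_0\le\Lambda_1\le\Lambda$ with $\Lambda/\Lambda_0=G$. The area
of $\Lambda\backslash\HH$ is $O((\log v)^5)$.

We compare three conformal metrics of curvature $-1$ on $X$: the smooth one,
$\mu_0$; the one coming from $\Gamma$, $\mu_1$; and the one coming from
$\Lambda_1$, $\mu_2$. By the Schwarz lemma, $\mu_0\le\mu_1$ and
$\mu_0\le\mu_2$. The cone points of $\mu_2$ correspond to those cycles of a
branch permutation $x$ that are shorter than its order $e$. The points of such
a cycle are fixed by $x^{e/p}$, for one of the $O(\log d)$ primes $p\mid e$.
So $\mu_2$ has at most $v^{2/3}$ cone points. By Gauss--Bonnet and
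(\ref{eq:genus}),
\begin{equation}\label{eq:deficit}
\operatorname{area}(\mu_i)-\operatorname{area}(\mu_0)=O(v^{1-\eta}),
\qquad i=1,2 .
\end{equation}

\emph{Short loops for $\mu_2$.} Choose $z_0\in\HH$ so that its least
displacement $s$ under $\Lambda\setminus\{1\}$ is as large as possible. The
disc $B$ of radius $s/2$ about $z_0$ embeds in $Y$, so $s=O(\log\log v)$. The
elements that move $z_0$ by exactly $s$ generate a non-elementary group.
Otherwise, there being no parabolic elements, they would fix a point or
preserve a geodesic; and moving $z_0$ directly away from it would increase all
their displacements. In particular $s\ge c$, by the Margulis lemma.

Apply Lemma~\ref{lem:escape} to a nonzero matrix entry of $w-1$, where $w$ is
the iterated commutator in eight letters that defines the third derived
subgroup. This gives a nontrivial $\lambda\in\Lambda_0$ that moves $z_0$, and
hence each point of $B$, by $O(\log\log v)$.

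Let $\mathcal U\subset X$ be the preimage under $f$ of the image of $B$. Its
$\mu_2$-area is at least $cd$. By (\ref{eq:deficit}) its $\mu_0$-area, and so
its $\mu_1$-area, is at least $v/(\log v)^6$. Every conjugate of $\lambda$ in
$\Lambda$ lies in $\Lambda_1$ and has no fixed point. So each point of
$\mathcal U$ is the base of a loop of $\mu_2$-length $O(\log\log v)$, which is
the image of a non-closed path under $\HH\to\Lambda_1\backslash\HH$.

\emph{Large discs for $\mu_1$.} In this paragraph, distances and areas refer
to $\mu_1$ unless otherwise stated. Let $P$ be the set of centers of embedded
discs of radius $1$ at which $\mu_0<\mu_1/2$. The area of each such disc
exceeds its $\mu_0$-area by at least $c$. This is because the holomorphic
self-maps of the unit disc with $h(0)=0$ and $|h'(0)|\le\frac12$ form a
compact family containing no isometry. By (\ref{eq:deficit}), $P$ can be
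covered by $O(v^{1-\eta})$ discs of radius $2$. Put
$\rho=\frac\eta{10}\log v$. The points within $\rho$ of $P$ or of a cone point
of $\mu_2$ have total area $O(e^\rho v^{1-\eta})$. By
Proposition~\ref{prop:thin}, $\Theta_{2\rho+2}$ has area
$O(e^{2\rho}v^{1-\eta})$. Both bounds are $o(v/(\log v)^6)$.

So some point of $\mathcal U$ lies in neither set. The $\mu_1$-disc
$\mathcal D$ of radius $\rho$ about it is embedded, and contains no cone point
of $\mu_2$. On $\mathcal D$ one has $\mu_2\ge\mu_0\ge\mu_1/2$. The short loop
at this point has $\mu_2$-length less than $\rho/2$, so it stays in
$\mathcal D$. But $\HH\to\Lambda_1\backslash\HH$ is an unramified covering
over the simply connected set $\mathcal D$. Every lift of the loop is
therefore closed, a contradiction.
\end{proof}

\section{Primitive Monodromy Groups}
\label{sec:groups}

In this section, $G$ is the monodromy group of a map $X\to Y$ of degree $d$,
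where $X$ is any curve of genus $g\ge2$. For $x\in G$, let $\fpr x$ and
$\cyc x$ denote the numbers of fixed points and of cycles of $x$, each divided
by $d$. A \emph{length} is a conjugation-invariant function
$r:G\to[0,\infty)$ with $r(1)=0$, $r(x^{-1})=r(x)$ and $r(xy)\le r(x)+r(y)$.
The following lemma is a quantitative form of the fixed-point method of
\cite{Zariski,GT}.

\begin{lemma}\label{lem:hurwitz}
Suppose $r$ is a length, $A\ge2$, and $\fpr x\le\exp(-\max(1,r(x))/A)$ for all
$x\ne1$. Then either $d\le400Ag$, or $G$ has a subgroup of index at most $A^C$
generated by elements whose lengths sum to at most $A^C$.
\end{lemma}

\begin{proof}
Suppose $d>400Ag$, and let $x_1,\dots,x_b$ be the branch permutations. The
Hurwitz formula gives
\[
0<2g(Y)-2+\sum_i(1-\cyc x_i)<\frac1{200A}.
\]
For $x\ne1$ one has $1-\cyc x\ge\frac12(1-\fpr x)\ge1/(4A)$. Hence $g(Y)=0$
and $b\le9A$. The $x_i$ generate $G$, and their product is $1$.

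Let $K=\lceil3600A^2\rceil$. Let $e_i$ be the greatest common divisor of the
integers $1\le a\le K$ with $r(x_i^a)\le2A\log K$, and let $e_i=\infty$ if
there are none. If $e_i$ is finite, then $r(x_i^{e_i})\le A^C$ by B\'ezout's
identity. If $a\le K$ is not a multiple of $e_i$, then $\fpr x_i^a\le K^{-2}$.
So $x_i$ has at most $2d/K$ cycles whose length is not a multiple of $e_i$.
Each other cycle splits into $e_i$ cycles of $x_i^{e_i}$. Since
$2b/K\le1/(200A)$, we obtain
\[
\sum_i\Bigl(1-\frac1{e_i}\Bigr)
+\sum_{e_i<\infty}\frac{1-\cyc x_i^{e_i}}{e_i}\ \le\ 2+\frac1{100A}.
\]

Suppose the first sum is at least $2$. Such a sum cannot lie strictly between
$2$ and $2+\frac1{42}$, so it equals $2$, and each finite $e_i$ is at most
$6$. A nonzero term of the second sum would then be at least $1/(24A)$. Hence
$x_i^{e_i}=1$ for each finite $e_i$, and the Galois closure has genus at most
$1$. This contradicts $g\ge2$.

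So the first sum is less than $2$, and at most three $e_i$ exceed $1$. If
three do, they define a finite triangle group, of order at most $\max(60,2K)$.
The corresponding Galois cover of the $b$-punctured sphere has genus zero. Its
fundamental group is generated by loops around its punctures, which are at
most $A^C$ in number. These map to conjugates of the $x_i^{e_i}$, and generate
the required subgroup of $G$.

Otherwise at most two $e_i$ exceed $1$, and at most one is infinite. Discard a
generator with the largest $e_i$. After relabeling, $G$ is generated by $x_1$,
with $e_1$ finite, and by elements $x_i$ with $e_i=1$. Then $x_1^{e_1}$ and
the $x_1^ax_ix_1^{-a}$, for $0\le a<e_1$ and $i\ne1$, generate a subgroup of
index at most $e_1$.
\end{proof}

\subsection{Nonabelian minimal normal subgroups}

\begin{proposition}\label{prop:nonabelian}
Let $G$ be primitive, with a minimal normal subgroup
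$M=S_1\times\dots\times S_m$ whose factors are nonabelian simple groups
embeddable in $\Sym_n$. Then $G$ has a subdegree at most $n^C\log g$.
\end{proposition}

\begin{proof}
The subgroup $M$ is transitive, so a point stabilizer $G_\omega$ permutes the
$S_i$ transitively. Let $\mathcal C_i\subset S_i$ be the copies of the set
provided by Lemma~\ref{lem:class}, and let $k\le n^C$ be their size. Their
union is invariant under conjugation and generates $M$. Applying it to
$\omega$ gives a $G_\omega$-stable set other than $\{\omega\}$. So there is a
subdegree at most $mk$, and it remains to bound $m$.

The projections $R_i$ of $M_\omega$ to the $S_i$ are either all proper or all
onto. In the second case, Scott's lemma~\cite{Scott} says that $M_\omega$ is a
product of diagonal subgroups, over the blocks of a partition of the indices.
No block is a singleton, since otherwise $M_\omega=M$. In both cases
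$d\ge2^m$.

Let $r(x)$ be the number of factors $S_i$ not centralized by $x$. This is a
length. We claim that it satisfies the hypothesis of Lemma~\ref{lem:hurwitz},
with $A=26k^2$. We may suppose that $x\ne1$ fixes $\omega$, so that
$r(x)\ge1$. Choose $s=(s_i)\in M$ uniformly at random. Then $x$ fixes
$s\omega$ exactly when $y=s^{-1}xsx^{-1}$ lies in $M_\omega$. The coordinates
of $y$ are
\[
y_i=s_i^{-1}\cdot xs_{i^*}x^{-1},\qquad\text{where } xS_{i^*}x^{-1}=S_i .
\]
For each $S_i$ not centralized by $x$, we give a necessary condition for
$y\in M_\omega$ that holds with probability at most $1-1/(2k^2)$.

If the $R_i$ are proper, the condition is $y_i\in R_i$. When $i^*\ne i$, the
element $y_i$ is uniform, and the probability is at most $\frac12$. When
$i^*=i$, the condition says that conjugation by $x$ fixes the coset $s_iR_i$.
Choose $c\in\mathcal C_i$ with $u=xcx^{-1}c^{-1}\ne1$. The element $u$ has at
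most $k^2$ conjugates in $S_i$, and each coset is moved by one of them. So $u$
moves a fraction at least $k^{-2}$ of the cosets, and $x$ moves at least half
as many.

If the $R_i$ are onto, choose a permutation $i\mapsto i'$ that preserves the
blocks and has no fixed point. The condition is $y_{i'}=\theta_i(y_i)$, where
$\theta_i$ is the isomorphism defining the diagonal. Fix all variables but
$s_i$. When $i^*=i$, the element $y_{i'}$ is fixed, and $y_i$ determines $s_i$
up to the proper subgroup centralized by $x$. The probability is then at most
$\frac12$. When $i^*\ne i$, either $y_{i'}$ is fixed and there is one
solution, or the condition has the form $\theta(s_i)=as_i^{-1}b$ with $\theta$
an automorphism. The solutions of the latter, if any, form a translate of the
set inverted by an automorphism. In a nonabelian group, such a set has density
at most $\frac34$.

Each condition involves at most four variables, and each variable occurs in at
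most four conditions. So at least $r(x)/13$ of the conditions are independent,
and the claim follows.

Now apply Lemma~\ref{lem:hurwitz}. If $d\le400Ag$, then $m\le\log_2(400Ag)$.
Otherwise a subgroup of index at most $A^C$ centralizes all but $A^C$ of the
factors. It meets the product of those factors trivially, so
$60^{m-A^C}\le A^C$. In both cases $m\le n^C\log g$.
\end{proof}

\subsection{Affine groups}

A primitive group with an abelian minimal normal subgroup has the form
$V\rtimes H$. Here $V$ is a vector space over a prime field, $|V|=d$, and
$H\le\mathit{GL}(V)$ is irreducible. For solvable $H$, the following dichotomy
is related to Seager's description of the solvable primitive groups of small
rank~\cite{Seager}.

\begin{proposition}\label{prop:affine}
Let $G=V\rtimes H$ be primitive, and suppose its nonabelian composition
factors embed in $\Sym_n$, where $n\ge4$. Then $d=O(g)$. Moreover, either $G$
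has a subdegree at most $(n\log_2d)^C\sqrt d$, or it satisfies conditions\/
{\rm(2)} and\/ {\rm(3)} of Proposition\/~{\rm\ref{prop:short}}.
\end{proposition}

\begin{proof}
Let $r(x)$ be the logarithm of the order of the subspace spanned by the
vectors $xw-w$, $w\in V$. This is a length. If $x\ne1$ has a fixed point, then
$\fpr x=e^{-r(x)}\le\frac12$. So Lemma~\ref{lem:hurwitz} applies with $A=2$.
In its second alternative, a subgroup of bounded index has bounded orbits, so
$d$ is bounded. In either case $d=O(g)$.

Put $\lambda=\log_2d$. If $H$ permutes the summands of a decomposition of $V$
into $m\ge2$ nonzero subspaces, their union is an $H$-stable set of size at
most $md^{1/m}\le\lambda\sqrt d$. So suppose there is no such decomposition.
Let $B$ be a maximal abelian normal subgroup of $H$. By Clifford's theorem,
$V$ is a homogeneous $B$-module. Hence $B$ spans a field
$\FF\subset\operatorname{End}V$, and is cyclic. The group $H$ acts on $\FF$ by
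automorphisms, with kernel the centralizer $H_0$ of $B$. In particular, each
element of $B$ has at most $\lambda$ conjugates.

Suppose $H_0=B$. Then $H$ is metacyclic of order at most $\lambda d$, which
gives (2). A nontrivial element of $B$ fixes only $0$. An element of
$H\setminus B$ moves some $a\in\FF$, and its fixed space $W$ satisfies
$W\cap aW=0$. So $|W|\le\sqrt d$, which gives (3).

Suppose instead $H_0\ne B$. Let $E/B$ be a minimal normal subgroup of $H/B$
inside $H_0/B$. By the maximality of $B$, the center of $E$ is $B$. We find
noncommuting $c_1,c_2\in E$ whose images in $E/B$ have prime order at most
$\max(n,\lambda^2)$, and have at most $n^C\lambda^2$ conjugates under $H$.

If $E/B$ is elementary abelian, representatives of distinct cosets are
eigenvectors, with distinct characters, for the conjugation action of $E$ on
$\operatorname{End}_\FF V$. So $|E/B|\le\lambda^2$, and any noncommuting pair
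will do. Otherwise $E/B=S_1\times\dots\times S_m$, with the $S_i$ nonabelian
simple. The preimages of distinct $S_i$ commute, since $B$ is central and the
$S_i$ are perfect. Noncentral elements, one from each preimage, are therefore
linearly independent, and $m\le\lambda^2$. Take $c_1,c_2$ above two
noncommuting elements of the set in $S_1$ provided by Lemma~\ref{lem:class}.

Let $p$ be the order of $c_i$ modulo $B$. A conjugate of $c_i$ is determined,
up to $p$ choices, by its coset and its $p$th power. That power is a conjugate
of $c_i^p\in B$. So the pair $(c_1,c_2)$ has at most $(n\lambda)^C$ conjugates
under $H$. The subring of $\operatorname{End}V$ generated by $c_1,c_2$ is
finite and noncommutative. By Wedderburn's theorem, it contains a nonzero
singular element. Either the kernel or the image of this element is a nonzero
subspace of size at most $\sqrt d$. The union of its $H$-translates has size
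at most $(n\lambda)^C\sqrt d$, and contains a nonzero orbit.
\end{proof}

\section{Parametrizations by Radicals}
\label{sec:final}

\begin{theorem}\label{thm:key}
Let\/ $\Gamma$ be a congruence group, and let $f:X_\Gamma\to Y$ be an
indecomposable map of curves, of degree greater than $1$. Suppose $f$ is not
the projection to the curve of a larger congruence group. If every nonabelian
composition factor of the monodromy group of $f$ embeds in $\Sym_n$, where
$n\ge4$, then $v(\Gamma)\le n^C$.
\end{theorem}

\begin{proof}
We may assume $v$ is large, so that $2\le g\le v$ by (\ref{eq:genus}). The
invariance group of the nonconstant map $f\circ\varpi$ is discrete, so it is a
congruence group. As $f$ is indecomposable and is not a projection, this group
is $\Gamma$. By Corollary~\ref{cor:subdegree}, all subdegrees of the primitive
monodromy group $G$ exceed $v/(\log v)^5$, and so does $d=\deg f$.

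If $G$ has a nonabelian minimal normal subgroup,
Proposition~\ref{prop:nonabelian} gives $v/(\log v)^5\le n^C\log v$. Otherwise
Proposition~\ref{prop:affine} applies, and $d=O(v)$. Its second alternative is
excluded by Proposition~\ref{prop:short}. Its first gives
$v/(\log v)^5\le(n\log v)^C\sqrt v$. In both cases $v$ is bounded by a fixed
power of $n$.
\end{proof}

\begin{theorem}\label{thm:parameter}
Let $t$ be a modular function, and let\/ $\Gamma_t$ be its invariance group in
$\PSL(2,\RR)$. If $j$ is $n$-radical in $t$, then $v(\Gamma_t)\le n^C$.
\end{theorem}

\begin{remark*}
For each $n$, only finitely many groups $\Gamma_t$ occur, up to conjugacy. In
the notation of \S\ref{sec:prelims}, both $D$ and the index in $\Gamma_0(D)^+$
are bounded.
\end{remark*}

\begin{proof}
Let $X=X_{\Gamma_t}$. By the Galois theory of the covers $X(L)\to X(1)$, the
field $\CC(t,j)$ is the function field of $\Gamma_t\cap\Gamma(1)$. So
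$\CC(t)\subset\CC(X)\subset\CC(t,j)$. If $\CC(X)=\CC(t)$, then $v\le120$ by
Lemma~\ref{lem:basic}. Otherwise let $\CC(Y)$ be a maximal proper subfield of
$\CC(X)$ containing $\CC(t)$. The map $X\to Y$ is indecomposable. It is not a
projection between modular curves, by the definition of $\Gamma_t$. Its
monodromy group is a section of the Galois group of $j$ over $\CC(t)$. So by
Lemma~\ref{lem:section}, Theorem~\ref{thm:key} applies.
\end{proof}

\begin{theorem}\label{thm:main}
If $j(\tau)$ and $j(N\tau)$ are both $n$-radical in some modular function $t$,
then the product of the primes $p>n$ that divide $N$ is at most $n^C$.
\end{theorem}

\begin{proof}
By Theorem~\ref{thm:parameter}, $v(\Gamma_t)\le n^C$. Change the variable
$\tau$ by an element of $\PGL^+(2,\QQ)$, so that
$\Gamma_t\le\Gamma_0(D)^+$. Take $L$ as in Lemma~\ref{lem:basic}. It suffices
to show that each prime $p>n$ dividing $N$ also divides $L$.

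The two functions have become $j\circ\alpha$ and $j\circ\beta$. Here
$\alpha,\beta$ are primitive integer matrices, and $\beta\alpha^{-1}$ is
proportional to $\operatorname{diag}(N,1)$. As $p\mid N$, at least one of
them, say $\alpha$, has rank one modulo $p$. The stabilizer of $j\circ\alpha$
in $\Gamma(1)$ then preserves a line in $\FF_p^2$, namely the kernel of
$\alpha$.

Suppose $p\nmid L$. Then $\Gamma(L)$ maps onto the simple group
$\PSL(2,\FF_p)$. So the group of permutations that it induces on the orbit of
$j\circ\alpha$ has $\PSL(2,\FF_p)$ as a quotient. Since $\Gamma(L)$ fixes $t$,
this makes $\PSL(2,\FF_p)$ a section of the Galois group of $j\circ\alpha$
over $\CC(t)$. By Lemma~\ref{lem:section} it embeds in $\Sym_n$. But it has an
element of order $p>n$, a contradiction.
\end{proof}

\begin{corollary}
There is a constant $p_0$ such that if $N$ has a prime factor greater than
$p_0$, then neither $X_0(N)$ nor the curve of any congruence subgroup of\/
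$\Gamma_0(N)$ has a map to $\mathbb{P}^1$ with solvable monodromy. For such
$N$, Ramanujan's modular equations of degree $N$ in signatures $2,3,4$ cannot
be parametrized by radicals in any modular function.
\end{corollary}

\begin{proof}
Take $n=4$. The function fields in question contain $j(\tau)$ and $j(N\tau)$.
In signature $r=2,3,4$, the modular equation relates $\alpha_r(\tau)$ to
$\alpha_r(N\tau)$, where $\alpha_r$ is a Hauptmodul for
$\Gamma_0(4),\Gamma_0(3),\Gamma_0(2)$ respectively~\cite{Maier}. So $j$ is a
rational function of $\alpha_r$, and the theorem applies again.
\end{proof}

\begin{remark*}
It is the prime factors of $N$ that are bounded, and not $N$ itself. The
groups $\SL(2,\ZZ_2)$ and $\SL(2,\ZZ_3)$ are prosolvable, as is the closure of
$\Gamma_0(p)$ in $\SL(2,\ZZ_p)$. So a parametrization by radicals in degree
$N_0$ yields one in every degree that divides a power of $6N_0$. Also, the
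restriction $p>n$ in (\ref{eq:main}) is needed. If all primes dividing $N$ are
less than $n$, then $j(N\tau)$ is $n$-radical in $j(\tau)$.
\end{remark*}

\appendix
\setcounter{theorem}{0}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\section*{Appendix. Three Facts from Group Theory}

The first is a case of the `escape from subvarieties' principle of Eskin,
Mozes and Oh~\cite{EMO}.

\begin{lemma}\label{lem:escape}
For each nonzero regular function $\Phi$ on $\PGL_2^k$, there is an $m_0$ with
the following property. If a set $\Sigma$ generates a non-elementary Fuchsian
group, then $\Phi$ is nonzero at some $k$-tuple of words of length at most
$m_0$ in $\Sigma^{\pm1}$.
\end{lemma}

\begin{proof}
The translates of $\Phi$ span a space of finite dimension $m_0$. Its
translates by tuples of words of length at most $m$ span a subspace, which
grows strictly with $m$ until it is stable under $\langle\Sigma\rangle^k$. So
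it is stable when $m=m_0$. If all these translates vanished at the identity,
$\Phi$ would vanish on $\langle\Sigma\rangle^k$, which is Zariski dense.
\end{proof}

\begin{lemma}\label{lem:section}
If $x$ is $n$-radical in $t$, then every nonabelian simple section of the
Galois group of $x$ over\/ $\CC(t)$ embeds in $\Sym_n$.
\end{lemma}

\begin{proof}
The Galois group of the normal closure of the defining tower has a normal
series whose factors are abelian or embed in powers of $\Sym_n$. A simple
section of an extension is a section of the kernel or of the quotient. So our
group $S$ is a quotient of some $H\le\Sym_n$, which we take to be minimal. The
stabilizer in $H$ of a point moved by $H$ maps to a proper subgroup of $S$, of
index at most $n$. The action of $S$ on its cosets is faithful.
\end{proof}

\begin{lemma}\label{lem:class}
A nonabelian simple group $S\le\Sym_n$ has a nonempty subset of size at most
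$n^C$ that is stable under $\operatorname{Aut}S$ and consists of elements of
prime order.
\end{lemma}

\begin{proof}
We use the classification, and may ignore finitely many groups. In an
alternating group, take the $3$-cycles. Let $S$ be of Lie type, of rank $k$
over $\FF_q$. The Landazuri--Seitz bounds on the degrees of
representations~\cite{LS} give $n\ge q^{ck}$. If $k$ is bounded, then
$|S|\le n^C$. Otherwise $S$ is classical, and we take the long root elements.
They differ from the identity by a matrix of rank at most $2$ in the natural
representation, so there are $q^{O(k)}$ of them.
\end{proof}

\end{document}
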